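\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\co}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sE}{\mathsf E}
\newcommand{\hPi}{\widehat\Pi}
\newcommand{\ol}{\overline}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ch}{Ch}
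\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Principal series beyond the socle for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hPi$ be a Hecke eigenspace in the completed cohomology of a definite unitary group, viewed as a representation of $\GL_n(K)$ with $K/\Q_p$ unramified. We show that one ordinary vector in $\hPi$ forces a principal series constituent for every separable permutation. For $n=3$ we obtain all six principal series predicted by Breuil and Herzig. No Taylor--Wiles or classicality hypothesis is needed, and there is a version modulo $p$. For $K=\Q_p$ we also prove a counterpart, for quotients, of Breuil's locally analytic socle conjecture.
\end{abstract}
\maketitle
\tableofcontents

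\section{Introduction}

We construct constituents of completed cohomology which are out of reach of the adjunction formulas used to study its socle. In this introduction we recall what is expected, state the results, and explain the proof for $\GL_3$.

Let $F/F^+$ be a CM extension in which the places above $p$ split, and let $u|p$ be a place of $F^+$ with $K=F^+_u$ unramified over $\Q_p$. A system of Hecke eigenvalues $\fm$ on a definite unitary group for $F/F^+$ cuts out an admissible unitary Banach representation $\hPi(\fm)$ of $\GL_n(K)$. We write $\hPi(\rho)$ when $\fm$ is attached to a Galois representation $\rho$.

For $n\geq 3$, what is known explicitly about $\hPi(\rho)$ concerns its \emph{sub}representations. In the crystalline case Breuil \cite{Br} predicted the principal series constituents in the socle of $\hPi(\rho)^{\an}$. Ding \cite{Di} obtained new cases by passing to Levi subgroups, and Breuil, Hellmann and Schraen \cite{BHS} proved the conjecture under Taylor--Wiles hypotheses. Larger subrepresentations were then built on this socle, for instance in \cite{BH2,Di2}.

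Much more is expected. Suppose that $\rho$ is upper triangular at $u$, generic and maximally non-split, and let $I(\chi)\subset\hPi(\rho)$ be the corresponding continuous principal series. According to Breuil and Herzig \cite{BH1} (see \cite{BHHMS} modulo $p$), all the $n!$ principal series $I(w\cdot\chi)$, $w\in S_n$, should be constituents. For $\GL_3(\Q_p)$ the expected shape is
\[
I(\chi)\ \text{---}\ \big(I(s_1\cdot\chi)\oplus I(s_2\cdot\chi)\big)\ \text{---}\ ?\ \text{---}\ \big(I(s_1s_2\cdot\chi)\oplus I(s_2s_1\cdot\chi)\big)\ \text{---}\ I(w_0\cdot\chi),
\]
where ``?'' is an unknown supersingular representation. The part to its left is found in \cite{BH1,BH2}. For $\GL_n(\Q_p)$ those papers reach the products of distinct commuting simple reflections. Extensions between principal series lead no further, and for $K\neq\Q_p$ they reach only $w=1$ \cite{Ha1,Ha2}.

Our main theorem passes the unknown constituents without identifying them. A permutation is \emph{separable} if it avoids the patterns $2413$ and $3142$. Let $J(\chi)$ be the unique constituent of $I(\chi)$ of maximal dimension (Lem.~\ref{lem:ps}); for generic $\chi$ it is $I(\chi)$ itself.

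\begin{theorem}[cf. Thm.~\ref{thm:global}, Cor.~\ref{cor:modp}]\label{thm:A}
If there is a non-zero map $I(\chi)\to\hPi(\fm)$ with $\chi$ unitary, then $J(w\cdot\chi)$ is a subquotient of $\hPi(\fm)$ for every separable $w\in S_n$. For $n=3$ this holds for all $w\in S_3$.
\end{theorem}

Here $\fm$ need not be classical, the Galois representation may be reducible, and $p$ is arbitrary. For $n=3,4,5,6$ there are $6,22,90,394$ separable permutations, against $3,5,8,13$ products of commuting simple reflections.

The same method gives the mirror image of the socle conjecture. Let $K=\Q_p$, and let $C(x,w)$ be Breuil's representation for the permutation $x$ of the weights and the refinement $w$.

\begin{theorem}[cf. Thm.~\ref{thm:cosocle}]\label{thm:B}
Suppose that $p$ splits completely in $F$. Let $\rho$ be automorphic, crystalline and very regular at $u$, and absolutely irreducible over $F(\mu_{p^\infty})$. An irreducible subquotient of a locally analytic principal series is a quotient of $\hPi(\rho)^{\an}$ if and only if it is one of the $n!$ representations $C(w_0,w)$.
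\end{theorem}

Unlike the socle, this list does not depend on the Hodge filtration. The filtration reappears when one asks which principal series receive a non-zero map from $\hPi(\rho)^{\an}$ (Thm.~\ref{thm:cosocle}(3)).

We do not obtain the whole prediction of Breuil and Herzig for $n\geq4$: the non-separable permutations remain open (Ex.~\ref{ex}). Nor do we determine Jordan--H\"older multiplicities, or the constituents which do not come from principal series.

The closest earlier result is due to Hu and Wang \cite{HW}. For $\GL_2(K)$ modulo $p$, under genericity and Taylor--Wiles hypotheses, they bound the dimension of the eigenspace, deduce that it is essentially self-dual, and conclude that its cosocle is a principal series. We take this use of duality from them. The new points are that a weak form of self-duality holds at every eigensystem, and that it can be iterated on Levi subgroups.

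\subsection*{Dimension}
We need to know that the Gelfand--Kirillov dimension of $\hPi(\fm)$ is at most that of a principal series (Prop.~\ref{prop:dim}). Such a bound was asked for in \cite[Rem.~6.2]{DPS2} and proved for $n=2$, $p>2$ by Sorgdrager \cite{So}. We follow his method of turning an infinitesimal character into equations for the characteristic variety. We bound the set of solutions by an isotropy argument modelled on the one for the global nilpotent cone \cite{Gi}. The bound is only a tool here, and we prove it because we know no reference for $n\geq3$.

\subsection*{Duality}
Completed cohomology $X$ has a dual $X^*$ of the same kind. The dual of the eigenspace $X^*[\fm]$ need not be $X[\fm]$. The dimension bound shows that it is a Koszul cohomology group of $X$, and the Artin--Rees lemma then shows that its constituents occur in $X[\fm]$ (Prop.~\ref{prop:dual}). As a result, Thm.~\ref{thm:A} for $(X^*,w)$ implies it for $(X,ww_0)$.

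\subsection*{Ordinary parts}
The properties of $X$ used above are inherited by its ordinary parts $\Ord_P(X)$, and principal series constituents can be carried back from the Levi subgroup (Prop.~\ref{prop:levi}). For $n=3$ we start from $w=1$. Duality on $\GL_2\times\GL_1$ and on $\GL_1\times\GL_2$ gives $s_1$ and $s_2$. The same applies to $X^*$, so duality on $\GL_3$ gives the remaining elements $w_0$, $s_1w_0$ and $s_2w_0$.

\section{Banach representations and duality}

\subsection{Notations and preliminaries}\label{sec:not}
Let $K/\Q_p$ be finite and unramified. Let $E$ be a finite extension of $K$, with ring of integers $\co$, uniformizer $\varpi$, residue field $k$ and valuation $v$, where $v(p)=1$. In order to argue by induction on Levi subgroups we put
\[
A=\prod_iM_{n_i}(\co_K),\qquad G=A[1/p]^\times\ \supset\ G_0=A^\times\ \supset\ G_1=1+pA\ \supset\ H=1+p^2A .
\]
Let $B=TN$ and $\ol B=T\ol N$ be the upper and lower triangular subgroups, $W$ the Weyl group and $w_0$ its longest element. Standard parabolic subgroups are written $P=L_PN_P$, with opposite $\ol P$. Put $d=d_G=\dim N$ and $c=\dim B$, dimensions being taken over $\Q_p$. The group $H$ is uniform of dimension $c+d$. Put $\Lambda=\co[[H]]$ and $\Lambda_E=\Lambda[1/p]$.

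Unless stated otherwise, a representation is an admissible Banach representation over $E$, and subrepresentations are closed. The continuous dual $\Pi\mapsto\Pi^\vee$ is an anti-equivalence with the category of finitely generated $\Lambda_E$-modules carrying a compatible action of $G$ \cite{ST1}. For a continuous character $\chi$ of $T$, let $I(\chi)=\Ind_{\ol B}^G\chi$ be the unnormalized continuous induction.

The graded ring of the local ring $k[[H]]$ is the symmetric algebra $S$ on $A\otimes_{\Z_p}k$. The trace form identifies its $\ol k$-points with $\fa=A\otimes_{\Z_p}\ol k$, which is a product of matrix algebras. Given $\Pi$, choose a finitely generated $\Lambda$-lattice $M^\circ\subset\Pi^\vee$. Let $\Ch(\Pi)\subset\fa$ be the support of $\gr(M^\circ/\varpi)$, and put $\dim\Pi=\dim\Ch(\Pi)$. For an irreducible closed $Z\subset\fa$ with $\dim Z\geq\dim\Pi$, let $m_Z(\Pi)$ be the length of $\gr(M^\circ/\varpi)$ at the generic point of $Z$. These invariants do not depend on $M^\circ$, and $m_Z$ is additive in exact sequences.

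We call $\Pi$, or its dual module, \emph{holonomic} if $\dim\Pi\leq d$, and \emph{small} if $\dim\Pi<d$. Let $\mathcal C$ be the quotient of the category of holonomic representations by the small ones.

\begin{lemma}\label{lem:quot}
Let $J$ be irreducible of dimension $d$ and let $\Pi$ be holonomic. If $J$ is a subquotient of $\Pi$ in $\mathcal C$, then it is a subquotient of $\Pi$.
\end{lemma}
\begin{proof}
By hypothesis there is a non-zero map from some $J'\subset J$, with $J/J'$ small, to a subquotient of $\Pi$. Since $J$ is irreducible, $J'=J$ and the map is injective.
\end{proof}

\subsection{Duality}
Put $\sE^i(M)=\Ext^i_{\Lambda_E}(M,\Lambda_E)$, viewed as a left module through $h\mapsto h^{-1}$. By Shapiro's lemma it does not change when $H$ is replaced by an open subgroup. Hence, if $G$ acts on $M$, conjugation defines an action of $G$ on $\sE^i(M)$ (compare \cite{Ko,ST3}). The ring $\Lambda_E$ is Auslander regular, and we use the following standard facts (see \cite[\S8]{ST2}, \cite[\S3]{DPS2}):
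\begin{equation}\label{eq:aus}
\sE^i(M)=0\ \text{ for }i<c+d-\dim M,\qquad \dim\sE^i(M)\leq c+d-i .
\end{equation}
For holonomic $\Pi$, define $\bD\Pi$ by $(\bD\Pi)^\vee=\sE^c(\Pi^\vee)$. By \eqref{eq:aus} and the long exact sequence, $\bD$ induces an exact contravariant functor on $\mathcal C$.

Let $\varepsilon(x)=N_{K/\Q_p}(x)\,|N_{K/\Q_p}(x)|_p$. For a root $\alpha:T\to K^\times$ put $\varepsilon_\alpha=\varepsilon\circ\alpha$, and let $\Delta=\prod_{\alpha>0}\varepsilon_\alpha^{-1}$. With $w(\chi)(t)=\chi(w^{-1}tw)$, define
\[
w\cdot\chi=w(\chi)\prod_{\alpha>0,\ w^{-1}\alpha<0}\varepsilon_\alpha^{-1},\qquad \chi^*=\chi^{-1}\Delta,\qquad \chi^\dagger=w_0(\chi)^{-1}.
\]
In additive notation, with $\varrho$ the formal half sum of the positive $\varepsilon_\alpha$, these characters are $w(\chi+\varrho)-\varrho$, $-\chi-2\varrho$ and $-w_0\chi$. Since $w_0\varrho=-\varrho$, we get
\begin{equation}\label{eq:dot}
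(w\cdot\chi^\dagger)^*=(ww_0)\cdot\chi .
\end{equation}

The first part of the next lemma is the Banach version of results in \cite{Ko,ST3}.

\begin{lemma}\label{lem:ps}
(1) One has $\sE^i(I(\chi)^\vee)=0$ for $i\neq c$, and $\bD I(\chi)\cong I(\chi^*)$.

(2) If $\chi$ is unitary, then $I(\chi)$ has finite length and exactly one constituent $J(\chi)$ of dimension $d$. In $\mathcal C$ one has $\bD J(\chi)\cong J(\chi^*)$.
\end{lemma}
\begin{proof}
(1) Put $\Lambda_E(G)=E[G]\otimes_{E[H]}\Lambda_E$, and define $\Lambda_E(\ol B)$ and $\sE^i_{\ol B}$ likewise for $\ol B$. Then $I(\chi)^\vee=\Lambda_E(G)\otimes_{\Lambda_E(\ol B)}\chi^{-1}$. Over $\Lambda_E$ this is a finite direct sum of conjugates of $\Lambda_E\otimes_{\co[[\ol B\cap H]]}\chi^{-1}$. Flat base change gives
\[
\sE^i(I(\chi)^\vee)\cong\Lambda_E(G)\otimes_{\Lambda_E(\ol B)}\big(\chi\otimes\sE^i_{\ol B}(1)\big).
\]
This is compatible with conjugation and with shrinking $H$, so it is $G$-equivariant.

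By Lazard, $\ol B\cap H$ is a Poincar\'e group of dimension $c$. Thus $\sE^i_{\ol B}(1)$ vanishes for $i\neq c$. For $i=c$ it is a line with the invariant lattice $\varprojlim_JH^c(J,\co)$, the limit being taken over small open subgroups $J\subset\ol B$ along corestriction. Now $H^c(J,E)=\wedge^c(\Lie\ol B)^\vee\otimes E$, and corestriction is multiplication by the index. So $t\in T$ acts by $\det(\Ad t\,|\Lie\ol B)^{-1}$ times a power of $p$. As it acts by a unit, it acts by $\Delta(t)^{-1}$. Hence the inducing character is $\chi\Delta^{-1}=(\chi^*)^{-1}$.

(2) By \cite[\S8]{He}, the reduction of $I(\chi)$ has finite length and is multiplicity free. All its constituents but one are subquotients of representations induced from characters of parabolic subgroups strictly larger than $\ol B$, and so have dimension $<d$. Since $\dim I(\chi)=d$, the first assertion follows. Thus $J(\chi)\cong I(\chi)$ in $\mathcal C$, and (1) gives the second.
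\end{proof}

\subsection{Parabolic induction}
Let $Z\subset\fa$ be the subspace of strictly lower triangular elements, which has dimension $d$. Let $P$ be a standard parabolic subgroup and $L=L_P$. Write $\ol{\mathfrak p}=\mathfrak l\oplus\ol{\mathfrak n}_P\subset\fa$ for the corresponding subalgebras, and put $Z_L=Z\cap\mathfrak l$. For a representation $\sigma$ of $L$, let $C_\sigma\subset\Ind_{\ol P}^G\sigma$ be the $G_1$-stable subspace of functions supported on $\ol PG_1$. The invariants of \S\ref{sec:not} only involve $H$, so they make sense for $C_\sigma$.

\begin{lemma}\label{lem:ind}
One has $\dim C_\sigma=\dim\sigma+d-d_L$. There is an integer $\kappa>0$, depending only on $P$, such that for holonomic $\sigma$
\[
m_Z(\Ind_{\ol P}^G\sigma)=m_Z(C_\sigma)=\kappa\,m_{Z_L}(\sigma).
\]
\end{lemma}
\begin{proof}
Over $H$, the space $C_\sigma$ is a direct sum of $\kappa=[G_1:(\ol P\cap G_1)H]$ conjugates of $\Ind_{\ol P\cap H}^H\sigma$ by elements of $G_1$, and $G_1$ acts trivially on $\fa$. The graded module of $\Ind_{\ol P\cap H}^H\sigma$ is obtained from that of $\sigma$ by extending scalars from $\gr k[[\ol P\cap H]]$ to $S$. Its support is therefore $\Ch(\sigma)+\ol{\mathfrak n}_P$, with the same multiplicities as $\Ch(\sigma)$. This proves the assertions on $C_\sigma$.

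Next, $\Ind_{\ol P}^G\sigma$ is the direct sum of the $g^{-1}C_\sigma$, for $g\in(\ol P\cap G_0)\backslash G_0/G_1$, and $\Ch(g^{-1}C_\sigma)\subset\Ad(g^{-1})\ol{\mathfrak p}$. A regular nilpotent element stabilizes only one flag of each type. So $Z\not\subset\Ad(g^{-1})\ol{\mathfrak p}$ unless $g$ is in the trivial double coset, and the other summands do not contribute to $m_Z$.
\end{proof}

In particular $m_Z(J(\chi))=m_Z(I(\chi))>0$.

\subsection{A bound for the dimension}
\subsubsection{A digression: nilpotent pencils}
Let $\Fr=\mathrm{id}\otimes(a\mapsto a^p)$ be the Frobenius of $\fa$, and put
\[
\mathcal X=\{x\in\fa\ |\ x+t\Fr(x)\text{ is nilpotent for all }t\in\ol k\}.
\]
In characteristic $0$, pencils of nilpotent elements are studied in \cite{CM}.

\begin{lemma}\label{lem:iso}
Let $O_1,O_2,O_3$ be nilpotent orbits in $\fa$, and let $Y\subset\fa\times\fa$ be an irreducible subvariety. Suppose that for general $(y,z)\in Y$ the span of $y$ and $z$ consists of nilpotent elements, and that $(y,z,y+z)\in O_1\times O_2\times O_3$. Then $\dim Y\leq\frac12\sum_i\dim O_i$.
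\end{lemma}
\begin{proof}
Let $\Phi=\ol k(Y)$ and $\Omega=\Omega^1_{\Phi/\ol k}$. For a nilpotent $x\in\fa_\Phi$, choose $g\in\fa_\Phi^\times$ with $g^{-1}xg$ strictly upper triangular, and put
\[
\theta(x)=\tr(x\,dg\,g^{-1})\in\Omega .
\]
Replacing $g$ by $gb$, with $b$ upper triangular, adds $\tr(g^{-1}xg\,db\,b^{-1})=0$. Multiplying $g$ on the right by a permutation matrix does not change $dg\,g^{-1}$. Any other choice of $g$ has the form $g'=gb_1wb_2$ by the Bruhat decomposition. Passing through $gb_1$ and $gb_1w=g'b_2^{-1}$, we see that $\theta(x)$ does not depend on $g$.

Take $g$ such that $g^{-1}xg$ is a Jordan matrix, hence constant. For a derivation $\partial$ of $\Phi$ put $a=\partial g\,g^{-1}$, so that $\partial x=[a,x]$. Then $d\theta(x)(\partial,\partial')=-\tr(x[a,a'])$. Thus $-d\theta(x)$ is the pull-back of the Kirillov form on $[\fa_\Phi,x]$. This form is non-degenerate, on a space whose dimension is that of the orbit of $x$.

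Let now $(y,z)$ be the generic point of $Y$. We claim that $\theta(y+z)=\theta(y)+\theta(z)$. On $\mathbb P^1_\Phi$, with coordinates $(s:t)$, choose a full flag at the generic point for which $sy+tz$ is strictly triangular, and extend it to a flag of subbundles. Extend $d$ to $\mathbb P^1_\Phi$ by $d(s/t)=0$. For local bases $g$ adapted to the flag, the expressions $\tr((sy+tz)\,dg\,g^{-1})$ glue, by the first computation above. They define a global section of $\co_{\mathbb P^1}(1)\otimes_\Phi\Omega$, that is, a linear form in $(s,t)$. Its value at a non-zero $(s,t)\in\ol k^2$ is $\theta(sy+tz)$, and the claim follows.

Consequently the map $\partial\mapsto(\partial y,\partial z,\partial(y+z))$ has isotropic image for the sum of the first two Kirillov forms minus the third. It is injective, and its source has dimension $\dim Y$.
\end{proof}

\begin{lemma}\label{lem:X}
One has $\dim\mathcal X\leq d$.
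\end{lemma}
\begin{proof}
Let $\mathcal X_0\subset\mathcal X$ be irreducible and locally closed, such that $x$, $\Fr(x)$ and $x+\Fr(x)$ lie in fixed orbits $O_1,O_2,O_3$ for $x\in\mathcal X_0$. Note that $\dim O_1=\dim O_2$. Let $Y$ be the closure of the image of
\[
\fa^\times\times\mathcal X_0\longrightarrow\fa\times\fa,\qquad(g,x)\longmapsto\big(\Ad(g)x,\ \Ad(g)\Fr(x)\big).
\]
A point in the fibre over $(y,z)$ is determined by $g$, and satisfies $z=\Ad(g\Fr(g)^{-1})\Fr(y)$. The Lang map $g\mapsto g\Fr(g)^{-1}$ has finite fibres, so our fibre has dimension at most $\dim\fa-\dim O_2$. By Lem.~\ref{lem:iso},
\[
\dim\mathcal X_0+\dim O_2\leq\dim Y\leq\dim O_2+\tfrac12\dim O_3 .
\]
Finally $\dim O_3\leq2d$.
\end{proof}

\subsubsection{Infinitesimal characters}
\begin{proposition}\label{prop:dim}
If $\Pi^{\an}$ has an infinitesimal character, then $\Ch(\Pi)\subset\mathcal X$. In particular $\Pi$ is holonomic.
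\end{proposition}
\begin{proof}
We follow the strategy of \cite{So}. Let $(e_i)$ be a $\Z_p$-basis of $A$, and put $b_i=[\exp(p^2e_i)]-1\in\Lambda$. For a small rational $a>0$, let $D_a$ be the completion of $\Lambda_E$ for the valuation
\[
v_a\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\big(v(c_\alpha)+a|\alpha|\big).
\]
By \cite[Thm.~4.5]{ST2}, $\gr D_a=k[\varpi^{\pm1}]\otimes_kS$, and the symbol $X_i$ of $b_i$ is the class of $e_i$. By \cite[Thm.~7.1]{ST2}, $M_a=D_a\otimes_\Lambda M^\circ$ is a base change of the dual of $\Pi^{\an}$. So the centre of the enveloping algebra acts on $M_a$ by scalars.

Fix a surjection $\Lambda^s\to M^\circ$ and use quotient filtrations. We claim that for $a$ small enough
\begin{equation}\label{eq:gr}
\gr M_a\cong k[\varpi^{\pm1}]\otimes_k\gr(M^\circ/\varpi).
\end{equation}
Choose a partial graded free resolution $S_2\to S_1\to S^s$ of $\gr(M^\circ/\varpi)$. It lifts to a partial filtered free resolution of $M^\circ/\varpi$. As $M^\circ$ is $\varpi$-torsion free, it lifts further to a partial free resolution $\Lambda^{s_2}\to\Lambda^{s_1}\to\Lambda^s$ of $M^\circ$. Give a basis vector of degree $m$ the valuation $am$, and take $a$ so small that all these valuations are $<v(\varpi)$. Terms divisible by $\varpi$ then do not contribute to the symbols of the two maps. So the graded complex of $D_a^{s_2}\to D_a^{s_1}\to D_a^s$ is $k[\varpi^{\pm1}]\otimes(S_2\to S_1\to S^s)$. It is exact in the middle and the valuations are discrete, so the second map is strict. This proves \eqref{eq:gr}.

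Take $a=1/(p^h(p-1))$ with $h$ large. The element $\partial_i=\log(1+b_i)$ is $p^2e_i$ in the Lie algebra. It has valuation $\frac1{p-1}-h$, attained by exactly two terms of the series, and its symbol is
\[
\pm\,p^{-h}\big(X_i^{p^h}\pm p^{-1}X_i^{p^{h+1}}\big),
\]
with signs independent of $i$.

Since $K$ is unramified, $A\otimes\co$ is a product of matrix algebras over $\co$. Let $Q$ be a non-constant coefficient of the characteristic polynomial on one factor. Through the trace form, $Q$ is an invariant homogeneous polynomial in the $e_i$ with coefficients in $\co$. By symmetrization, $M_a$ is killed by an element
\[
Q(\partial)+(\text{terms of lower degree in the }\partial_i),
\]
where $Q(\partial)$ is written in ordered monomials, and this element does not depend on $h$. As $v_a(\partial_i)\to-\infty$, the terms of lower degree do not contribute to its symbol for large $h$. Hence the reduction of $Q$, evaluated at the symbols of the $\partial_i$, kills $\gr M_a$.

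The symbol of $p$ takes every non-zero value on the $\ol k$-points of $k[\varpi^{\pm1}]$. Letting $Q$ vary and using \eqref{eq:gr}, we find that $\Fr^h(x)+t\Fr^{h+1}(x)$ is nilpotent for all $x\in\Ch(\Pi)$ and all $t\neq0$, hence for all $t$. Applying $\Fr^{-h}$ gives $x\in\mathcal X$. We conclude by Lem.~\ref{lem:X}.
\end{proof}

\section{Eigenspaces and ordinary parts}

\subsection{Eigenspaces and their duals}
Let $\bT$ be a commutative $\co$-algebra and let $\fm$ be the kernel of an $\co$-algebra map $\bT\to\co$.

\begin{definition}
A \emph{datum} for $G$ is a unitary representation $X$ of $G$, with an invariant unit ball $X^\circ$ on which $\bT$ acts $G$-equivariantly, such that
\begin{enumerate}
\item $X^\circ|_H$ is a finite direct sum of copies of the space of continuous functions $\mathcal C^0(H,\co)$;
\item the eigenspace $X[\fm]$ is holonomic.
\end{enumerate}
A unitary character $\chi$ of $T$ is \emph{ordinary} for $X$ if $\Hom_G(I(\chi),X[\fm])\neq0$.
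\end{definition}

The module $M=X^\vee$ has a $G$-stable lattice $M^\circ$ which is free over $\Lambda$. Put $M^*=\sE^0(M)$, with the lattice $\Hom_\Lambda(M^\circ,\Lambda)$ and the action of $\bT$ by functoriality. Let $X^*$ be the representation dual to $M^*$. It satisfies (1), and $X^{**}=X$. For an open subgroup $J\subset H$ we have
\begin{equation}\label{eq:level}
(X^{*\circ})^J=\Hom_\co\big((X^\circ)^J,\co\big).
\end{equation}
Under these identifications, inclusions are transposes of trace maps, and the Hecke operator $[JgJ]$ is the transpose of $[Jg^{-1}J]$.

For $y=(y_1,\dots,y_r)$ in $\bT$, let $H_j(y,M)$ be the Koszul homology. The Koszul complex of $M$ consists of free $\Lambda_E$-modules, and $\sE^0$ turns it into the Koszul complex of $M^*$. We obtain a spectral sequence, equivariant for $G$ and $\bT$,
\begin{equation}\label{eq:ss}
E_2^{ij}=\sE^i\big(H_j(y,M)\big)\ \Longrightarrow\ H_{r-i-j}(y,M^*).
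\end{equation}

\begin{lemma}\label{lem:AR}
Let $\mathfrak b\subset\bT$ be a finitely generated ideal. Let $V$ be a subquotient of some $M^{\oplus b}$, for the actions of $\Lambda_E$, $G$ and $\bT$, with $\mathfrak bV=0$. Then $V$ is a finite successive extension of subquotients of $M/\mathfrak bM$.
\end{lemma}
\begin{proof}
Write $V\subset Q$ with $Q$ a quotient of $M^{\oplus b}$. Generators of $\mathfrak b$ make $Q$ a finitely generated module over a polynomial ring $\Lambda_E[Y_1,\dots,Y_r]$. This ring is noetherian and the $Y_i$ are central. So the Artin--Rees lemma applies, and $V\cap\mathfrak b^mQ\subset\mathfrak bV=0$ for large $m$. Thus $V$ embeds in $Q/\mathfrak b^mQ$. Each $\mathfrak b^iQ/\mathfrak b^{i+1}Q$ is a quotient of a finite sum of copies of $M/\mathfrak bM$.
\end{proof}

\begin{proposition}\label{prop:dual}
Let $X$ be a datum. Then $X^*$ is a datum. If $J(\chi)$ is a subquotient of $X^*[\fm]$, then $J(\chi^*)$ is a subquotient of $X[\fm]$.
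\end{proposition}
\begin{proof}
As $M$ and $M^*$ are noetherian, we can choose a finite sequence $y$ in $\fm$ with $(y)M=\fm M$ and $(y)M^*=\fm M^*$. The $H_j(y,M)$ are killed by $(y)$, so they are holonomic by Lem.~\ref{lem:AR}. By \eqref{eq:aus}, the terms $E_2^{ij}$ of \eqref{eq:ss} vanish for $i<c$ and are all holonomic. Hence all the $H_j(y,M^*)$ are holonomic. The case $j=0$ shows that $X^*$ is a datum.

Now exchange $M$ and $M^*$ in \eqref{eq:ss}. Again $E_2^{ij}=0$ for $i<c$, so the corner term gives
\[
\sE^c(M^*/\fm M^*)\cong H_{r-c}(y,M).
\]
By Lem.~\ref{lem:AR}, $\bD(X^*[\fm])$ is therefore a finite successive extension of subquotients of $X[\fm]$. Since $\bD$ is exact on $\mathcal C$, Lem.~\ref{lem:ps}(2) and Lem.~\ref{lem:quot} show that $J(\chi^*)$ is a subquotient of $\bD(X^*[\fm])$. Being irreducible, it is a subquotient of $X[\fm]$.
\end{proof}

\subsection{Ordinary parts}
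We recall some properties of Emerton's functor $\Ord_P$ \cite[\S\S3--4]{Em}. It is right adjoint to $\Ind_{\ol P}^G$ on admissible smooth representations over $\co/\varpi^m$, and on admissible unitary representations. Let $V$ be admissible smooth and let $N_0\subset N_P$ be compact open. An element $z$ of the centre of $L_P$ which contracts $N_0$ acts on $V^{N_0}$, locally finitely, by $\sum_{n\in N_0/zN_0z^{-1}}nz$. Then $\Ord_P(V)$ is identified with the direct summand of $V^{N_0}$ on which these operators are invertible. The counit of the adjunction sends the function supported on $\ol PN_0$, with constant value $f\in\Ord_P(V)$ on $N_0$, to $f\in V^{N_0}$.

\begin{proposition}\label{prop:levi}
Let $X$ be a datum for $G$, let $P$ be a standard parabolic subgroup, and put $L=L_P$.

(1) $\Ord_P(X)$ is a datum for $L$, with the same ordinary characters as $X$.

(2) If the representation $J_L(\chi)$ of $L$ is a subquotient of $\Ord_P(X)[\fm]$, then $J(\chi)$ is a subquotient of $X[\fm]$.
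\end{proposition}
\begin{proof}
The module $(X^\circ/\varpi^m)^{N_P\cap H}$ is an injective smooth representation of $L\cap H$ over $\co/\varpi^m$. Its direct summand $\Ord_P(X^\circ/\varpi^m)$ is injective and admissible. So it is a finite sum of copies of $\mathcal C^0(L\cap H,\co/\varpi^m)$, compatibly with $m$. This gives the first condition in the definition of a datum (see also \cite[\S4]{BD}).

Let $\sigma$ be a subrepresentation of $\Ord_P(X)[\fm]=\Ord_P(X[\fm])$, and let $\Pi_\sigma\subset X[\fm]$ be the image of $\Ind_{\ol P}^G\sigma$. We claim that $C_\sigma\to\Pi_\sigma$ is injective. Put $N_1=N_P\cap G_1$ and $\sigma^\circ=\sigma\cap\Ord_P(X^\circ)$. It suffices to show that $\mathcal C^0(N_1,\sigma^\circ/\varpi)\to X^\circ/\varpi$ is injective. As $N_1$ is pro-$p$, this can be checked on $N_1$-invariants. There the map is the inclusion $\sigma^\circ/\varpi\subset\Ord_P(X^\circ/\varpi)\subset(X^\circ/\varpi)^{N_1}$.

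It follows that $\dim C_\sigma\leq d$, so $\dim\sigma\leq d_L$ by Lem.~\ref{lem:ind}. Hence $\Ord_P(X)$ is a datum. The assertion on ordinary characters follows from adjunction and induction in stages.

Since $\Pi_\sigma$ contains $C_\sigma$ and is a quotient of $\Ind_{\ol P}^G\sigma$, Lem.~\ref{lem:ind} also gives
\[
m_Z(\Pi_\sigma)=\kappa\,m_{Z_L}(\sigma).
\]
Take $\sigma_1\subset\sigma_2$ with $\sigma_2/\sigma_1\cong J_L(\chi)$. Then $m_Z(\Pi_{\sigma_2}/\Pi_{\sigma_1})=\kappa\,m_{Z_L}(J_L(\chi))>0$, so $\Pi_{\sigma_2}/\Pi_{\sigma_1}$ has dimension $d$. It is a quotient of $\Ind_{\ol P}^GJ_L(\chi)$, hence a subquotient of $I(\chi)$. Therefore $J(\chi)$ is one of its constituents.
\end{proof}

Let $\mathbf h(X)$ be the closure of the image of $\bT[T]$ in the endomorphisms of the dual of $\Ord_B(X^\circ)$. This dual is finite free over $\co[[T\cap H]]$, so $\mathbf h(X)$ is a finite $\co[[T\cap H]]$-algebra without $\varpi$-torsion. The dual is a faithful finite $\mathbf h(X)$-module. By Nakayama's lemma, the $\co$-algebra maps $\mathbf h(X)\to\co$ are thus exactly the systems of eigenvalues of $\bT[T]$ in $\Ord_B(X)$. The next statement is a form of the usual duality in Hida theory.

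\begin{proposition}\label{prop:hida}
If $\chi$ is ordinary for $X$, then $\chi^\dagger$ is ordinary for $X^*$.
\end{proposition}
\begin{proof}
Let a subscript $r\geq2$ denote intersection with $1+p^rA$. Put $J=\ol N_rT_rN_2$ and $J'=w_0Jw_0^{-1}=\ol N_2T_rN_r$. Let $T^+$ be the monoid of those $t\in T$ with $tN_2t^{-1}\subset N_2$. For admissible smooth $V$, the module $\Ord_B(V)^{T_r}$ is the summand of $V^J$ on which the operators $[JtJ]$, $t\in T^+$, are invertible. Indeed, a sufficiently contracting operator carries a given finite set of vectors fixed by $T_rN_2$ into $V^J$. The same description holds with $J'$ in place of $J$.

By \eqref{eq:level}, the operator $[JtJ]$ on $(X^{*\circ}/\varpi^m)^J$ is the transpose of $[Jt^{-1}J]$ on $(X^\circ/\varpi^m)^J$. Conjugation by $w_0$ turns the latter into $[J't'J']$, where $t'=w_0t^{-1}w_0^{-1}\in T^+$. So $\Ord_B(X^{*\circ}/\varpi^m)^{T_r}$ and $\Ord_B(X^\circ/\varpi^m)^{T_r}$ are dual $\bT$-modules, and $t$ is adjoint to $t'$. Passing to the limit over $m$ and $r$, we get an isomorphism of $\bT$-algebras $\mathbf h(X^*)\cong\mathbf h(X)$ sending $t$ to $t'$. Since $\chi(t')=\chi^\dagger(t)$, the proposition follows.
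\end{proof}

\subsection{Separable permutations}
The separable permutations are those obtained from the element of $S_1$ by repeated direct sums and skew sums \cite{BBL}. These operations place two permutation matrices as diagonal blocks and as antidiagonal blocks respectively. The map $w\mapsto ww_0$ preserves separability and exchanges the two kinds of sum. An element of $W=\prod_iS_{n_i}$ is called separable if all its components are.

\begin{theorem}\label{thm:local}
Let $X$ be a datum for $G$ and let $\chi$ be ordinary for $X$. Then $J(w\cdot\chi)$ is a subquotient of $X[\fm]$ for every separable $w\in W$.
\end{theorem}
\begin{proof}
We use induction on $d_G$, for all data at once. If $d_G=0$, then $G=T$ and there is nothing to prove.

Suppose first that some component of $w$ is a direct sum. Then $w$ is a separable element of the Weyl group of $L=L_P$ for a proper standard parabolic subgroup $P$, and $w\cdot\chi$ is the same for $L$ and for $G$. By Prop.~\ref{prop:levi}(1) and induction, $J_L(w\cdot\chi)$ is a subquotient of $\Ord_P(X)[\fm]$. We conclude by Prop.~\ref{prop:levi}(2).

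Otherwise every component of $w$ with $n_i>1$ is a skew sum, so $ww_0$ falls under the first case. By Prop.~\ref{prop:dual} and Prop.~\ref{prop:hida}, we may apply that case to $X^*$ and $\chi^\dagger$. Thus $J(ww_0\cdot\chi^\dagger)$ is a subquotient of $X^*[\fm]$. By \eqref{eq:dot} we have $(ww_0\cdot\chi^\dagger)^*=w\cdot\chi$, and Prop.~\ref{prop:dual} finishes the proof.
\end{proof}

\section{Local-global compatibility}

\subsection{Ordinary eigensystems}
We use the setting of \cite[\S3.1]{Di}, except that $K=F^+_u$ may be any unramified extension of $\Q_p$. Let $\mathbf G$ be the definite unitary group, and fix a place $\tilde u$ of $F$ above $u$, so that $\mathbf G(F^+_u)\cong G=\GL_n(K)$. Fix a level $U^u=U^pU^u_p$ away from $u$ which is maximal at the other places above $p$. Fix also an irreducible algebraic representation $V$ of $\prod_{v|p,\,v\neq u}\mathbf G(F^+_v)$, with a $U^u_p$-stable lattice. Put
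\[
X=\Big(\mathcal C^0\big(\mathbf G(F^+)\backslash\mathbf G(\mathbb A^\infty_{F^+})/U^p,E\big)\otimes_EV\Big)^{U^u_p}.
\]
Let $\bT$ be the closure of the algebra of endomorphisms of $X^\circ$ generated by the spherical Hecke operators at the split places prime to $p$ where the level is maximal. Put $\hPi(\fm)=X[\fm]$.

The groups $\mathbf G(F^+)\cap gU^uHg^{-1}$ are finite and $H$ is torsion free, so they are trivial. Hence $X^\circ|_H$ is a finite sum of copies of $\mathcal C^0(H,\co)$.

The only arithmetic input in this subsection is the following theorem: the locally analytic vectors of any Hecke eigenspace in the completed cohomology of $\mathbf G$ have an infinitesimal character. It is proved in \cite[\S9.9]{DPS1} when the residual representation is irreducible, and in \cite{PQ} in general. It applies to $\hPi(\fm)^{\an}$, whose vectors are locally algebraic at the other places above $p$. By Prop.~\ref{prop:dim}, $X$ is therefore a datum for every $\fm$, and Thm.~\ref{thm:local} gives the following.

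\begin{theorem}\label{thm:global}
Let $\chi$ be unitary with $\Hom_G(I(\chi),\hPi(\fm))\neq0$. Then $J(w\cdot\chi)$ is a subquotient of $\hPi(\fm)$ for every separable $w\in S_n$, and in particular for every $w$ if $n\leq3$.
\end{theorem}

\begin{corollary}\label{cor:modp}
Let $\ol\fm$ be a maximal ideal of $\bT$ with residue field $k$, and put $\pi=(X^\circ/\varpi)[\ol\fm]$. Let $\ol\chi:T\to k^\times$ be a smooth character with $\Hom_G(\Ind_{\ol B}^G\ol\chi,\pi)\neq0$. Let $w$ be separable, and suppose that $\Ind_{\ol B}^G(w\cdot\ol\chi)$ is absolutely irreducible. Then it is a subquotient of $\pi$, after a finite extension of $k$.
\end{corollary}
\begin{proof}
The pair $(\ol\fm,\ol\chi)$ defines a maximal ideal of $\mathbf h(X)$. This ring is finite over $\co[[T\cap H]]$ and has no $\varpi$-torsion. So after enlarging $E$, the pair lifts to a system of eigenvalues $(\fm,\chi)$ in $\Ord_B(X)$. By Thm.~\ref{thm:global}, $I(w\cdot\chi)=J(w\cdot\chi)$ is a subquotient of $\hPi(\fm)$. The lattice induced on it by $X^\circ$ has reduction $\Ind_{\ol B}^G(w\cdot\ol\chi)$. This reduction is a subquotient of $X^\circ[\fm]/\varpi\subset\pi$.
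\end{proof}

\subsection{The locally analytic cosocle}
From now on $p$ splits completely in $F$, so that $K=\Q_p$ and $c=n(n+1)/2$. Let $\rho:\Gal(\ol F/F)\to\GL_n(E)$ be conjugate self-dual as in \cite[\S3.3]{Di}, with ideal $\fm\subset\bT$. We assume that
\begin{itemize}
\item $\hPi(\rho)=X[\fm]$ has non-zero locally algebraic vectors;
\item $\rho$ is absolutely irreducible over $F(\mu_{p^\infty})$.
\end{itemize}
Let $\rho'\cong\rho^\vee\otimes\varepsilon^{1-n}$ be the conjugate of $\rho$ under $\Gal(F/F^+)$. At each finite level, summation over double cosets is a perfect pairing between forms with coefficients in $V$ and in $V^\vee$. By \eqref{eq:level} it identifies $X^*$ with the analogue of $X$ for $V^\vee$. The transpose of a Hecke operator is the operator of the inverse double coset, so $X^*[\fm]=\hPi(\rho')$.

\begin{lemma}\label{lem:tan}
The ring $\bT$ is noetherian, and the maximal ideal of $\bT_\fm$ is generated by $c$ elements.
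\end{lemma}
\begin{proof}
The ring $\bT$ is topologically generated by the coefficients of a polarized pseudocharacter unramified outside a finite set, so it is noetherian. As $\rho$ is absolutely irreducible, the tangent space of $\bT[1/p]$ at $\fm$ embeds in $H^1(F^+,\ad\rho)$. The locally algebraic vectors are dense in $X$, and their Galois representations are crystalline of fixed weights at the places $v|p$, $v\neq u$. Hence every tangent vector is de Rham at these places (\cite{WWE}, \cite[\S2]{NT}).

The representation $\rho$ comes from a cuspidal representation of $\GL_n$, whose local components are generic. By \cite[\S1]{Al}, the local cohomology of $\ad\rho$ therefore satisfies $H^1=H^1_f$ away from $p$, while $H^1_g=H^1_f$ and $H^2=0$ above $p$. By the main theorem of \cite{Th}, irreducibility over $F(\mu_{p^\infty})$ implies $H^1_f(F^+,\ad\rho)=0$. So the tangent space injects into $H^1(F_{\tilde u},\ad\rho)/H^1_f(F_{\tilde u},\ad\rho)$. This space has dimension $n^2-n(n-1)/2=c$.
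\end{proof}

At such points Prop.~\ref{prop:dual} can be sharpened. The argument is a variant of the passage from a dimension bound to flatness in \cite{GN}.

\begin{theorem}\label{thm:selfdual}
One has $\sE^i(\hPi(\rho)^\vee)=0$ for $i\neq c$, and $\bD\hPi(\rho)\cong\hPi(\rho')$. For every continuous character $\chi$ of $T$,
\begin{equation}\label{eq:hom}
\Hom_G\big(\hPi(\rho)^{\an},I(\chi)^{\an}\big)\cong\Hom_G\big(I(\chi^*)^{\an},\hPi(\rho')^{\an}\big).
\end{equation}
\end{theorem}
\begin{proof}
Let $y=(y_1,\dots,y_c)$ in $\fm$ generate the maximal ideal of $\bT_\fm$. Then $\bT[1/p]/\fm=E$ is a direct factor of $\bT[1/p]/(y)$. Let $e$ be the corresponding idempotent. The modules $eH_j(y,M)$ are killed by $\fm$, so they are holonomic by Lem.~\ref{lem:AR}.

Apply $e$ to \eqref{eq:ss}, with $r=c$. The terms with $i<c$ vanish. Therefore $eH_j(y,M^*)=0$ for $j>0$, and $\sE^c(M/\fm M)\cong M^*/\fm M^*$. By symmetry $eH_j(y,M)=0$ for $j>0$. The spectral sequence then has a single row, and $\sE^i(M/\fm M)=0$ for $i\neq c$.

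The distribution algebra $D=D(H,E)$ is flat over $\Lambda_E$, and $(\Pi^{\an})^\vee=D\otimes_{\Lambda_E}\Pi^\vee$ \cite[Thm.~5.2, 7.1]{ST2}. Together with Lem.~\ref{lem:ps}(1), this shows that the duals of the four representations in \eqref{eq:hom} have finite resolutions by finitely generated projective $D$-modules, and that their $\Ext^i_D(-,D)$ vanish for $i\neq c$. On such modules $\Ext^c_D(-,D)$ is an anti-equivalence. It is compatible with the action of $G$ and with base change from $\Lambda_E$, which gives \eqref{eq:hom}.
\end{proof}

Suppose moreover that $\rho_{\tilde u}$ is crystalline and very regular. We follow the notation of \cite[\S4]{Di}. Let $h_1<\dots<h_n$ be the Hodge--Tate weights and $\phi_1,\dots,\phi_n$ the Frobenius eigenvalues. Put $\lambda=(i-1-h_i)_i$ and $\psi_w=\bigotimes_i\mathrm{unr}(\phi_{w^{-1}(i)}p^{i-n})$. Let $\chi_\mu$ be the algebraic character of weight $\mu$, and $\delta_B$ the modulus character. For $x,w\in S_n$ put
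\[
\chi(x,w)=\chi_{x\cdot\lambda}\,\psi_w\,\delta_B^{-1},\qquad I(x,w)=I(\chi(x,w))^{\an},
\]
where $x\cdot\lambda$ is the usual dot action on weights. Let $w^{\alg}(w)\in S_n$ be the permutation of the weights in the triangulation attached to the refinement $w$. The socle conjecture says that $C(x,w)$ embeds in $\hPi(\rho)^{\an}$ if and only if $x\leq w^{\alg}(w)$. We use two known facts.
\begin{enumerate}
\item[(a)] The socle of $I(x,w)$ is $C(x,w)$, and its other constituents are the $C(y,w)$ with $y>x$. For $y\geq x$ there is a surjection $I(x,w)\to I(y,w)$. In particular $I(w_0,w)=C(w_0,w)$ (\cite{OS}, \cite{Br}).
\item[(b)] If no $C(y,w)$ with $y>x$ embeds in $\hPi(\rho)^{\an}$, then every map $C(x,w)\to\hPi(\rho)^{\an}$ extends uniquely to $I(x,w)$. This is the adjunction formula of \cite{BH2}, which generalizes \cite[Thm.~B]{BC}.
\end{enumerate}
Applying (b) to a maximal $y$, we deduce
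\begin{equation}\label{eq:crit}
\Hom_G\big(I(x,w),\hPi(\rho)^{\an}\big)\neq0\iff C(y,w)\hookrightarrow\hPi(\rho)^{\an}\ \text{ for some }y\geq x .
\end{equation}

\begin{theorem}\label{thm:cosocle}
Keep the above assumptions on $\rho$.

(1) Let $C$ be an irreducible subquotient of a locally analytic principal series of $G$. Then $C$ is a quotient of $\hPi(\rho)^{\an}$ if and only if $C\cong C(w_0,w)$ for some $w\in S_n$.

(2) If $w^{\alg}(w_0w)=1$, then $\dim\Hom_G(\hPi(\rho)^{\an},C(w_0,w))=\dim\Hom_G(C(1,w),\hPi(\rho)^{\an})$.

(3) Suppose that the socle conjecture holds for $\rho'$, as it does under the hypotheses of \cite{BHS}. Then
\[
\Hom_G\big(\hPi(\rho)^{\an},I(x,w)\big)\neq0\iff x\geq w_0\,w^{\alg}(w_0w).
\]
\end{theorem}
\begin{proof}
We mark the objects attached to $\rho'$ with a prime, and number its Frobenius eigenvalues by $\phi'_i=p^{n-1}\phi_i^{-1}$. Then $\lambda'=-w_0\lambda$ and $\psi'_w=\psi_w^{-1}\delta_B$. It follows that $\chi(x,w)^*=\chi'(xw_0,w)$, so \eqref{eq:hom} reads
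\begin{equation}\label{eq:xw}
\Hom_G\big(\hPi(\rho)^{\an},I(x,w)\big)\cong\Hom_G\big(I'(xw_0,w),\hPi(\rho')^{\an}\big).
\end{equation}
Dualizing a triangulation reverses the order of its graded pieces. Hence $w'^{\alg}(w)=w_0\,w^{\alg}(w_0w)\,w_0$. Part (3) now follows from \eqref{eq:xw} and from \eqref{eq:crit} for $\rho'$.

The classical forms in $X$ and in $X^*$ are dual semisimple Hecke modules. So $C'(1,w)$ occurs in $\hPi(\rho')^{\an}$ with the same non-zero multiplicity as $C(1,w)$ in $\hPi(\rho)^{\an}$. By \eqref{eq:crit}, the right side of \eqref{eq:xw} is non-zero for $x=w_0$. This proves the ``if'' part of (1). If $w^{\alg}(w_0w)=1$, then $w'^{\alg}(w)=1$, and no $C'(y,w)$ with $y\neq1$ embeds in $\hPi(\rho')^{\an}$ (\cite{Br}, see \cite[Thm.~4.3(1)]{Di}). So (b) gives (2).

It remains to prove the ``only if'' part of (1). Let $C$ be a quotient of $\hPi(\rho)^{\an}$ as in the statement. Its dual $C^\vee$ is a non-zero submodule of $\Ext^c_D(M',D)$, where $M'$ is the dual of $\hPi(\rho')^{\an}$. Since $R\Hom_D(M',D)$ is concentrated in degree $c$,
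\[
0\neq H^cR\Hom_D\big(C^\vee,R\Hom_D(M',D)\big)=H^cR\Hom_D\big(M',R\Hom_D(C^\vee,D)\big).
\]
Thus $\Ext^i_D(C^\vee,D)\neq0$ for some $i\leq c$. In other words, $C$ has dimension at least $d$ in the sense of \cite[\S8]{ST2}.

The infinitesimal character of $C$ is that of $C(1,w)$, which is regular and integral. By \cite{OS}, $C$ has the form $\mathcal F_{\ol P}^G(\mathcal L,\pi_P)$, with $\mathcal L$ simple in category $\mathcal O$ and $\ol P$ maximal for $\mathcal L$. Its dimension is at most $\dim G/\ol P$ \cite{SS}. So $P=B$, and $\mathcal L$ is the simple Verma module of its block. Hence $C=I(\chi)^{\an}$ with $\chi$ of weight $w_0\cdot\lambda$. Write $\chi^*=\chi_{\lambda'}\psi\delta_B^{-1}$ with $\psi$ smooth. We must show that $\psi=\psi'_w$ for some $w$.

By \eqref{eq:hom} there is a non-zero map $f:I(\chi^*)^{\an}\to\hPi(\rho')^{\an}$. Put $N_0=N\cap H$, and consider the functions supported on $\ol BN_0$ which are polynomial on $N_0$. Their $G$-translates span a dense subspace, so $f$ does not kill them all. Grade them by the height of their $T$-weights, and let $q$ be a weight vector of minimal height with $f(q)\neq0$.

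For $n\in N_0$, the difference $nq-q$ has smaller height, so $f(q)$ is fixed by $N_0$. For $t\in T^+$, the sum $\sum_{n\in N_0/tN_0t^{-1}}ntq$ equals $\chi^*(t)\chi_\mu(t)q$, for a fixed weight $\mu$, up to translates of polynomials of smaller height. So $f(q)$ is an eigenvector in the Jacquet--Emerton module of $\hPi(\rho')^{\an}$, for a locally algebraic character with smooth part $\psi$. This gives a point of the eigenvariety above $\rho'$. By global triangulation (see \cite[\S3.3]{Di}), $\psi$ comes from a triangulation of $\rho'_{\tilde u}$. Therefore $\psi=\psi'_w$ for some $w$, and $C\cong C(w_0,w)$.
\end{proof}

We finish with the first case in which Thm.~\ref{thm:global} falls short of the prediction of \cite{BH1}.

\begin{example}\label{ex}
Let $G=\GL_4(\Q_p)$, and suppose that $\rho_{\tilde u}$ is upper triangular, generic and maximally non-split. The subrepresentation constructed in \cite{BH1} accounts for the five elements $1,s_1,s_2,s_3,s_1s_3$. The Weyl groups of the three maximal standard Levi subgroups contain $11$ elements in all, and their translates by $w_0$ are $11$ others. Thm.~\ref{thm:global} gives these $22$ principal series. The remaining permutations $2413$ and $3142$ are exchanged by $w\mapsto ww_0$, and neither lies in a proper standard parabolic subgroup. We do not know whether the two corresponding principal series occur in $\hPi(\rho)$.
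\end{example}

\end{document}
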